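\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{assumptions}[lemma]{Assumptions}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Realizing the subalgebras $A(n)$]{Realizing the subalgebras $A(n)$ of the Steenrod algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

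\begin{abstract}
For every prime $p\geq 5$ and every $n\geq 0$ we construct a finite spectrum whose mod $p$ cohomology is free of rank one over the subalgebra $A(n)$ of the Steenrod algebra. It is a stable summand of a product of $n+1$ lens spaces. The main step is to show that the lens space of dimension $2p^N-1$ inherits the multiplication of $BC_p$ after smashing with the mod $p$ Moore spectrum. This follows from a dimension estimate in a free filtered $E_2$-algebra. As a further application we obtain a form of James periodicity with coefficients in the Moore spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The mod $p$ cohomology of a spectrum is a module over the Steenrod algebra $\A$, and it is an old problem to decide which modules arise in this way. Among the most natural finite candidates are the subalgebras $A(n)$. At an odd prime $A(n)$ is generated by $\beta,P^1,\dots,P^{p^{n-1}}$ and has dimension $2^{n+1}p^{n(n+1)/2}$.

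Mitchell \cite{Mi} proved that the action of $A(n)$ on itself extends to an action of $\A$. He also constructed finite complexes whose cohomology is free over $A(n)$, which were the first finite complexes of arbitrarily high type. A second construction, due to J.~Smith \cite[Appendix C]{Ra}, enters the proof of the periodicity theorem \cite{HS}. In both constructions the rank over $A(n)$ grows rapidly with $n$. This leaves the following question: is there a finite spectrum whose cohomology is free of rank \emph{one} over $A(n)$? We call it the realization problem for $A(n)$.

The Moore spectrum solves it for $n=0$. For $A(1)$ and $A(2)$ at the prime $2$ see \cite{DM} and \cite{BE}. The usual tool is Toda's obstruction theory \cite{To}, which realizes a module $V$ if $\operatorname{Ext}_{\A}^{s,s-2}(V,V)=0$ for all $s\geq3$. For $V=A(n)$ the vanishing line disposes of these groups only above a value of $s$ that grows with $n$. To our knowledge there was no prime at which $A(n)$ was known to be realizable for infinitely many $n$. The analogous problem for the exterior subalgebras asks for the Smith--Toda complexes. These have recently been constructed at every height, but at a prime depending on the height \cite{OA}; see also \cite{An}.

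This article solves the problem for all primes $p\geq5$. We prove in Theorem \ref{main} that \emph{for every such prime and every $n\geq0$ there is a finite spectrum whose cohomology is free of rank one over $A(n)$}. The primes $2$ and $3$ are not covered, see \ref{small}.

Put $N=n+1$ and let $Y$ be the lens space of dimension $2p^N-1$. The cohomology of $Y$ is a quotient Hopf algebra of that of $BC_p$, so $GL_N(\F_p)$ acts on $H^*(Y^N)$. We show in \ref{summands} that a twisted Steinberg summand of this module is a copy of $A(n)$. The idea of finding $A(n)$ as such a summand is Mitchell's \cite{Mi}, who used the coinvariants of $GL_N(\F_p)$, and stable splittings by the Steinberg idempotent go back to \cite{MP}. The difficulty is that the multiplication of $BC_p$ does not restrict to $Y$, so that the action is at first purely algebraic.

We prove in \ref{lens} that the multiplication does restrict after smashing with the Moore spectrum. For this we lift the class $y^{p^N}\in H^*(\CP^\infty)$, on a suitable skeleton, to a primitive class in mod $p$ stable cohomotopy, Theorem \ref{primitive}. The generator $y$ itself lifts only over $\CP^{p-1}$. We therefore form its power in the free filtered $E_2$-algebra on two cells, one for $y$ and one for its failure to extend. A divided derivative on this algebra is an equivalence in a large range, \ref{estimate}, and it kills the power in question modulo $p$. No Ext-groups have to be computed. The $E_2$-structure on the skeletal filtration of $\CP^\infty$ that we use appears in Lurie's work \cite{Lu2}. The homology calculation rests on Cohen's theorem \cite{Co}, and the estimate is a homological stability statement, phrased through a superposition product as in \cite{RW}.

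So far this realizes $A(n)$ tensored with the cohomology of the Moore spectrum. We remove the extra factor by comparing with a second summand, taken from $H^*(Y^{N+1})$.

\section{Filtered $E_2$-algebras}

In \ref{sub:skeleta} we fix conventions and describe the skeletal filtration of $\CP^\infty$. In \ref{sub:universal} we construct the algebra $B$ that records the powers of $y$. The dimension estimate is proved in \ref{sub:estimate}.

\subsection{The skeletal filtration}\label{sub:skeleta}

\begin{assumptions}
Throughout, $p\geq5$ is a prime and $n\geq0$. We put
\[ N=n+1,\qquad M=p^N,\qquad k=p^{N-1}. \]
Spectra are $p$-local, and cohomology has coefficients in $\F_p$. The Moore spectrum $\Sph/p$ is given its unital multiplication. A finite spectrum has \textbf{dimension $\leq d$} if its cohomology vanishes above degree $d$. It then has a cell structure without cells above dimension $d$.
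\end{assumptions}

\begin{definition}
Let $\Fil$ be the $\infty$-category of \textbf{filtered spectra} $\cdots\to X(w)\to X(w+1)\to\cdots$, $w\in\Z$, with the Day convolution $\otimes$. Let $DX$ be the internal dual of $X$, and let $\gr X$ be the sum of the cofibers $\gr_wX=X(w)/X(w-1)$. The functor $\gr$ is symmetric monoidal and preserves colimits. We write $S^{d,w}$ for the object that equals $S^d$ in filtrations $\geq w$ and vanishes below. An object built from finitely many of these is called \textbf{finite}.
\end{definition}

If $X$ is finite and $\gr_uX$ has dimension $\leq d$ for all $u\leq w$, then $X(w)$ has dimension $\leq d$.

Let $\Gamma$ be the filtered spectrum with $\Gamma(w)=\Sigma^\infty\CP^w_+$. Then $(\Gamma\otimes\Gamma)(w)$ is the suspension spectrum of the $2w$-skeleton of $\CP^\infty\times\CP^\infty$. We identify $\CP^w$ with the symmetric product $SP^w(S^2)$. The addition of $SP^\infty(S^2)$ then defines a map $\mu\colon\Gamma\otimes\Gamma\to\Gamma$.

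\begin{lemma}\label{coalgebra}
The object $\Gamma$ is an $E_2$-coalgebra in $\Fil$, and $\mu$ is a map of $E_2$-coalgebras. The resulting ring $H^*(\gr\Gamma)$ is $\F_p[y]$, with $y$ in degree $2$ and filtration $1$.
\end{lemma}

\begin{proof}
A configuration of $r$ little discs gives a collapse map $S^2\to\bigvee_rS^2$, and hence a homomorphism of commutative monoids
\[ SP^\infty(S^2)\to SP^\infty\bigl(\textstyle\bigvee_rS^2\bigr)=SP^\infty(S^2)^r. \]
It sends $SP^w(S^2)$ into the union of the products $\prod_i SP^{w_i}(S^2)$ with $\sum w_i\leq w$. These maps form a coaction of the little discs operad by cellular maps. They commute with the addition because they are homomorphisms. For $r=2$ both components are homotopic to the identity. So the coproduct is a cellular approximation of the diagonal, and it induces the cup product.
\end{proof}

Consequently $D\Gamma$ and $D(\Gamma\otimes\Gamma)$ are $E_2$-algebras, and both $D\mu$ and the canonical map $D\Gamma\otimes D\Gamma\to D(\Gamma\otimes\Gamma)$ are $E_2$-maps.

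\begin{definition}
Let $J$ be the cofiber of the canonical map $S^{2,p}\to S^{2,1}$. Thus $\gr J$ consists of $S^2$ in filtration $1$ and $S^3$ in filtration $p$.
\end{definition}

\begin{lemma}\label{linear}
There is a map $\varphi_1\colon\Gamma\to J$ that is the identity on $\gr_1$ and satisfies $\varphi_1\mu\simeq\varphi_1\mathrm{pr}_1+\varphi_1\mathrm{pr}_2$.
\end{lemma}

\begin{proof}
A map $X\to S^{2,w}$ is the same as a map of spectra $(\operatorname{colim}X)/X(w-1)\to S^2$. Hence $[X,J]=[X(p-1)/X(0),S^2]$. For $X=\Gamma$ and for $X=\Gamma\otimes\Gamma$ the source has dimension $\leq 2p-2$. The fiber of $S^2\to\Sigma^2H\Z_{(p)}$ has no homotopy below degree $2p-1$. So the two groups are $H^2(\CP^\infty;\Z_{(p)})$ and $H^2(\CP^\infty\times\CP^\infty;\Z_{(p)})$. We take for $\varphi_1$ the standard generator, which is primitive.
\end{proof}

\subsection{The algebra of powers}\label{sub:universal}

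Let $F=\bigoplus_{i\geq0}F_i$ be the free $E_2$-algebra on $DJ$, where
\[ F_i=\bigl(E_2(i)_+\wedge (DJ)^{\otimes i}\bigr)_{h\Sigma_i}. \]
We call $i$ the \textbf{weight}. Each $F_i$ is finite, because $E_2(i)/\Sigma_i$ has the homotopy type of a finite complex.

\begin{remark}
The graded object $F$ is an $E_\infty$-coalgebra. Its coproduct is the $E_2$-map $\Delta\colon F\to F\otimes F$ that extends the diagonal $DJ\to (DJ\otimes 1)\oplus(1\otimes DJ)$.

Indeed, consider the augmentation ideal as a functor from augmented graded $E_2$-algebras, with $\otimes$, to graded objects of $\Fil$, with $\oplus$. The unit of the source is initial and the target is cocartesian, so this functor is canonically lax symmetric monoidal \cite[2.4.3.9]{Lu1}. Its left adjoint, the free algebra functor, is therefore oplax symmetric monoidal \cite{HHLN}. Finally, the diagonal makes every object an $E_\infty$-coalgebra with respect to $\oplus$.
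\end{remark}

\begin{definition}
Let $B_i=DF_i$. These objects form a graded $E_\infty$-algebra $B$ in $\Fil$, and $B_i(w)=0$ for $w<i$. The dual of $\varphi_1$ extends to an $E_2$-map $F\to D\Gamma$. We denote the adjoints of its components by
\[ \varphi_i\colon\Gamma\to B_i. \]
In particular $\varphi_0\colon\Gamma\to S^{0,0}$ is the counit.
\end{definition}

\begin{lemma}\label{binomial}
The map $\varphi_M\mu$ is homotopic to the sum over $0\leq i\leq M$ of the composites
\[ \Gamma\otimes\Gamma\xrightarrow{\varphi_i\otimes\varphi_{M-i}}B_i\otimes B_{M-i}\to B_M. \]
\end{lemma}

\begin{proof}
Consider the two $E_2$-maps $F\to D\Gamma\to D(\Gamma\otimes\Gamma)$ and $F\to F\otimes F\to D(\Gamma\otimes\Gamma)$. They agree on $DJ$ by \ref{linear}, so they are homotopic. Restrict to $F_M$ and pass to adjoints.
\end{proof}

\begin{remark}\label{basis}
We have $H^d(\gr B)=H_{-d}(\gr F)$, and $\gr F$ is the free $E_2$-algebra on $S^{-2}\vee S^{-3}$. Call the two generators $v$ and $t$. A class has \textbf{type} $(a,j)$ if it lies in the summand that is homogeneous of degree $a$ in $v$ and of degree $j$ in $t$. It then has weight $i=a+j$ and lies in filtration $i+(p-1)j$ of $B$. The \textbf{defect} of a class of weight $i$ in $H^d(\gr B)$ is $2i-d$. Type and defect are additive in products.

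By Appendix \ref{app:cohen}, $H^*(\gr B)$ is the free graded commutative algebra on the following classes.
\begin{enumerate}
\item[(i)] A homogeneous basis of the free Lie algebra on $v$ and $t$. A basis element of type $(a,j)$ has defect $a-1$.
\item[(ii)] For each basis element $u$ of odd degree and type $(a,j)$ and each $r\geq1$, the classes $\xi^ru$ and $\beta\xi^ru$. They have type $(p^ra,p^rj)$ and defects $p^ra-1$ and $p^ra-2$.
\end{enumerate}
So $H^*(\gr B)$ has a basis of elements $v^bg$, where $g$ runs through the monomials in the generators other than $v$. We call these monomials \textbf{reduced}.
\end{remark}

\begin{lemma}\label{slope}
Put $\sigma=(p-1)/p$. A reduced monomial of type $(a,j)$ has defect at least $\sigma(a-j-1)$.
\end{lemma}

\begin{proof}
Consider the additive quantity $\text{defect}-\sigma(a-j)$. On a Lie element of type $(a,j)$ it equals $a/p+\sigma j-1$. This is nonnegative if $a,j\geq1$. The remaining Lie basis elements other than $v$ are $[v,v]$ and $t$, where it equals $1-2\sigma$ and $\sigma-1$. Both have odd degree and occur at most once in a monomial. Together they therefore contribute at least $-\sigma$.

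If $u$ has odd degree and type $(a,j)$, then on $\xi^ru$ and $\beta\xi^ru$ the quantity is at least $p^{r-1}(a+(p-1)j)-2$. This is nonnegative because $u\neq v$.
\end{proof}

\subsection{The dimension estimate}\label{sub:estimate}

\begin{definition}
Since $B_k(k)=\gr_kB_k$, the map $\gr_k\varphi_k\colon S^{2k}\to\gr_kB_k$ defines a map $\kappa\colon S^{2k,k}\to B_k$. Let $K$ be the graded $B$-module $B/\kappa$. There are cofiber sequences
\begin{equation}\label{cofiber}
S^{2k,k}\otimes B_{i-k}\xrightarrow{\ \kappa\ }B_i\to K_i,
\end{equation}
where $B_{i-k}=0$ for $i<k$.
\end{definition}

\begin{lemma}\label{derivative}
On $H^*(\gr B)$, multiplication by $\kappa$ induces the map
\[ v^bg\longmapsto\binom bk v^{b-k}g\qquad(g\text{ reduced}). \]
\end{lemma}

\begin{proof}
The homology $\F_p[y]$ of $\gr D\Gamma$ is concentrated in even degrees. Hence the bracket and the Bockstein vanish on it, and $F\to D\Gamma$ sends $v$ to $y$ and all other generators to zero. The map we want is therefore the coefficient of $y^k$ in the map induced by the $E_2$-map
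\[ F\xrightarrow{\ \Delta\ }F\otimes F\to D\Gamma\otimes F. \]
This sends $v$ to $y\otimes1+1\otimes v$ and $t$ to $1\otimes t$. All brackets with $y\otimes1$ vanish. So a Lie element $u$ of length at least two is sent to $1\otimes u$. By naturality of $\xi$ and $\beta$ the same holds for the generators in \ref{basis}(ii). Thus $v^bg$ is sent to $(y\otimes1+1\otimes v)^b(1\otimes g)$.
\end{proof}

\begin{lemma}\label{estimate}
\leavevmode
\begin{enumerate}
\item[(i)] The spectra $(K_i\otimes K_{M-i})(2M)$ for $0<i<M$ and $(S^{2k,k}\otimes K_{M-k})(2M)$ have dimension $\leq2M-1$.
\item[(ii)] The spectrum $K_M(2M)$ has dimension $\leq2M+1$. It carries a cohomology class whose restriction to $B_M(M)=\gr_MB_M$ is $v^M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lucas' theorem $\binom bk$ is prime to $p$ for $k\leq b<M$ and divisible by $p$ for $b=M$. We apply \ref{derivative} to \eqref{cofiber}. For $i<M$ the map induced by $\kappa$ is onto, and $H^*(\gr K_i)$ has as a basis the elements $v^bg$ of weight $i$ with $b<k$. For $i=M$ there are exactly two further classes, both in filtration $M$. One is $v^M$, in degree $2M$. The other comes from $v^{M-k}$ in the cokernel and has degree $2M+1$.

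Let $v^bg$ have type $(i-j,j)$, with $b<k$. Then $g$ has type $(a,j)$ with $a\geq i-j-k+1$. By \ref{slope} the defect of $v^bg$ is at least
\[ \sigma(i-k-2j). \]
The objects $K_i\otimes K_{M-i}$, $S^{2k,k}\otimes K_{M-k}$ and $K_M$ have their associated graded in the filtrations $M+(p-1)j$. Apart from the two exceptional classes, the cohomology in such a filtration therefore lies in degrees at most $2M-\sigma(M-2k-2j)$. The filtration is at most $2M$ exactly when $j\leq M/(p-1)$, and then
\begin{equation}\label{inequality}
M-2k-2j\ \geq\ M\Bigl(1-\frac2p-\frac2{p-1}\Bigr)\ >\ 0
\end{equation}
because $p\geq5$. This proves (i) and the first claim of (ii).

It also shows that $K_M(2M)/K_M(M)$ has dimension $\leq2M-1$. Hence the class $v^M\in H^{2M}(K_M(M))$ extends over $K_M(2M)$.
\end{proof}

\section{Multiplications modulo $p$}

In \ref{sub:primitive} we turn the estimate into a primitive cohomotopy class. In \ref{sub:lens} we use this class to compress the multiplication of $BC_p$ into a lens space.

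\subsection{A primitive cohomotopy class}\label{sub:primitive}

\begin{theorem}\label{primitive}
There is a stable map $f\colon\CP^{2M}_+\to\Sigma^{2M}\Sph/p$ with the following properties.
\begin{enumerate}
\item[(i)] It is null on $\CP^{M-1}_+$, and its image in $H^{2M}(\CP^{2M})$ is $y^M$.
\item[(ii)] On the $4M$-skeleton of $\CP^\infty\times\CP^\infty$ we have $f\mu\simeq f\,\mathrm{pr}_1+f\,\mathrm{pr}_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The fiber of $\Sph/p\to H\F_p$ has no homotopy below degree $2p-3$. So the class of \ref{estimate}(ii) lifts to a map $K_M(2M)\to\Sigma^{2M}\Sph/p$. Put $K'=K\otimes_BK$. There is a cofiber sequence
\[ S^{2k,k}\otimes K_{M-k}\to K_M\to K'_M. \]
Every map to $\Sigma^{2M}\Sph/p$ from a spectrum of dimension $\leq2M-1$ is null. By \ref{estimate}(i) our lift therefore extends to a map $h\colon K'_M(2M)\to\Sigma^{2M}\Sph/p$. We define $f$ to be the composite
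\[ \Gamma(2M)\xrightarrow{\varphi_M}B_M(2M)\to K'_M(2M)\xrightarrow{\ h\ }\Sigma^{2M}\Sph/p. \]
Part (i) holds because $B_M(M-1)=0$ and $\varphi_M^*(v^M)=y^M$.

For (ii) we write $f\mu$ as a sum according to \ref{binomial}. The terms with $i=M$ and $i=0$ are $f\,\mathrm{pr}_1$ and $f\,\mathrm{pr}_2$. The natural map from $\otimes$ to $\otimes_B$ gives commutative squares
\[ \xymatrix{B_i\otimes B_{M-i}\ar[r]\ar[d] & B_M\ar[d]\\ K_i\otimes K_{M-i}\ar[r] & K'_M.} \]
So each term with $0<i<M$ factors through $(K_i\otimes K_{M-i})(2M)$. It is null by \ref{estimate}(i).
\end{proof}

\subsection{Lens spaces}\label{sub:lens}

\begin{definition}
Let $Y=S^{2M-1}/C_p$, the $(2M-1)$-skeleton of $BC_p$. We put
\[ H_m=H^*(Y^m)=\Lambda(x_1,\dots,x_m)\otimes\F_p[y_1,\dots,y_m]/(y_1^M,\dots,y_m^M). \]
Since $M$ is a power of $p$, the action of $G_m=GL_m(\F_p)$ on $H^*(BC_p^m)$ descends to $H_m$. It commutes with $\A$. The $x_i$ and the $y_i$ each span a copy of the standard module $W=\F_p^m$.
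\end{definition}

\begin{theorem}\label{lens}
There is a map $\Sph/p\wedge(Y\times Y)_+\to\Sph/p\wedge Y_+$ whose composite with the inclusion into $\Sph/p\wedge BC_{p+}$ is induced by the multiplication of $BC_p$.
\end{theorem}

\begin{proof}
Let $\widehat Y=S^{4M-1}/C_p$. The space $Y\times Y$ has dimension $4M-2$, so the multiplication compresses to a map $\nu\colon Y\times Y\to\widehat Y$. By \ref{primitive}(i) the map $f$ factors through $\CP^{2M}/\CP^{M-1}$. Pulling back along $\widehat Y\to\CP^{2M}$ we obtain a map
\[ U\colon\widehat Y/Y\to\Sigma^{2M}\Sph/p \]
that lifts $y^M$. Let $\bar\nu\colon(Y\times Y)_+\to\widehat Y/Y$ be induced by $\nu$. The composite $Y\times Y\to\widehat Y\to\CP^{2M}$ is homotopic to
\[ Y\times Y\to\CP^{M-1}\times\CP^{M-1}\xrightarrow{\ \mu\ }\CP^{2M}, \]
because both classify the same line bundle and $\CP^{2M}\to\CP^\infty$ is $(4M+1)$-connected. Hence $U\bar\nu$ is null by \ref{primitive}.

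The relative diagonal $\widehat Y/Y\to\widehat Y/Y\wedge\widehat Y_+$, the map $U$ and the multiplication of $\Sph/p$ define a map
\[ \Theta\colon\Sph/p\wedge\widehat Y/Y\to\Sigma^{2M}\Sph/p\wedge\widehat Y_+. \]
On integral homology it is the cap product with $y^M$, from $H_d(\widehat Y,Y;\F_p)$ to $H_{d-2M}(\widehat Y;\F_p)$. This is an isomorphism for $d\leq4M-1$, and the source vanishes for larger $d$. So the fiber of $\Theta$ has no homotopy below degree $4M-1$. In particular $\Theta$ is injective on homotopy classes of maps out of $(Y\times Y)_+$.

Consider the composite of $\bar\nu$ with the unit $\widehat Y/Y\to\Sph/p\wedge\widehat Y/Y$. Its image under $\Theta$ is the diagonal of $Y\times Y$ followed by $U\bar\nu\wedge\nu$, which is null. So the composite itself is null, and $(Y\times Y)_+\to\Sph/p\wedge\widehat Y_+$ lifts to $\Sph/p\wedge Y_+$. We extend this lift using the multiplication of $\Sph/p$.
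\end{proof}

\begin{corollary}\label{action}
For every $e\in\F_p[G_m]$ the endomorphism $1\otimes e$ of $H^*(\Sph/p)\otimes H_m$ is induced by a self map of $\Sph/p\wedge Y^m_+$.
\end{corollary}

\begin{proof}
The elements with this property form a subring. The group $G_m$ is generated by permutation matrices, diagonal matrices and one elementary matrix. Permutations act on $Y^m$. The power maps of $BC_p$ preserve $Y$ by cellular approximation. The elementary matrix is realized by the diagonal of $Y$ followed by the map of \ref{lens}. In each case the effect on cohomology is the right one, since $H^*(BC_p^m)\to H_m$ is onto.
\end{proof}

\section{The realization problem}

In \ref{sub:free} we find a free $A(n)$-module of rank one in $H_N$. In \ref{sub:mult} we show that it is cut out by an idempotent, and that a copy of it is cut out of $H_{N+1}$. The main theorem is proved in \ref{sub:main}. The representation theory that we need is collected in Appendix \ref{app:GL}.

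\subsection{A free module}\label{sub:free}

\begin{definition}
For $1\leq j\leq N$ let $\delta_j=\det\bigl(y_i^{p^a}\bigr)_{1\leq i\leq j,\ 0\leq a<j}$ be the Moore determinant. We put
\[ \omega=(\delta_1\cdots\delta_{N-1})^{p-1}\delta_N^{p-3},\qquad z=x_1\cdots x_N\,\omega\in H_N,\qquad z'=z\,x_{N+1}\in H_{N+1}. \]
\end{definition}

\begin{lemma}\label{free}
The module $A(n)z$ is free of rank one.
\end{lemma}

\begin{proof}
We use Milnor's description of $\A$ \cite{Mil}. Every nonzero left ideal of the finite connected Hopf algebra $A(n)$ contains the top class $P^RQ_0\cdots Q_n$, where $R=(p^{N-1}-1,\dots,p-1)$. So it suffices to show that this class does not kill $z$. The $Q_a$ are derivations with $Q_ax_i=y_i^{p^a}$ and $Q_ay_i=0$. Hence $Q_0\cdots Q_nz=\pm\delta_N\omega$.

The operation $P^R$ extracts the coefficient of $\xi^R=\prod_{j=1}^{N-1}\xi_{N-j}^{p^j-1}$ from the multiplicative coaction
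\[ y_i^{p^a}\longmapsto\sum_{a\leq b<N}y_i^{p^b}\otimes\xi_{b-a}^{p^a}. \]
By the Cauchy--Binet formula the coaction sends $\delta_j$ to
\[ \sum_I\det\bigl(y_i^{p^b}\bigr)_{i\leq j,\ b\in I}\otimes\det\bigl(\xi_{b-a}^{p^a}\bigr)_{a<j,\ b\in I}, \]
where $I$ runs through the $j$-element subsets of $\{0,\dots,N-1\}$, and $\xi_i=0$ for $i<0$. The second factor has its largest degree exactly for $I=\{N-j,\dots,N-1\}$. For this $I$ the first factor is $\delta_j^{p^{N-j}}$.

Now give $\xi_i$ the auxiliary degree $i$. In the second factor for this $I$, the term belonging to a bijection $a\mapsto\pi(a)$ has auxiliary degree $\sum_ap^a(\pi(a)-a)$. By the rearrangement inequality this is maximal only for the increasing bijection, whose term is $\xi_{N-j}^{1+p+\dots+p^{j-1}}$. The product of the $(p-1)$-st powers of these terms is $\xi^R$. It follows that
\[ P^R(\delta_N\omega)=\delta_N^{p-2}\prod_{j=1}^{N-1}\delta_j^{(p-1)p^{N-j}}. \]

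Order monomials lexicographically with $y_N>\dots>y_1$. The leading monomial of $\delta_j$ is $\prod_{i\leq j}y_i^{p^{i-1}}$. In the leading monomial of the displayed polynomial the exponent of $y_i$ is therefore at most $\sum_{j=i}^N(p-1)p^{N-j+i-1}<M$. So the polynomial is nonzero in $H_N$.
\end{proof}

\subsection{Two multiplicities}\label{sub:mult}

We write $[V:L]$ for the multiplicity of a simple module $L$ as a composition factor of $V$.

\begin{lemma}\label{simple}
The modules $L=\F_p[G_N]z$ and $L'=\F_p[G_{N+1}]z'$ are absolutely simple, and
\[ L\cong\St_N\otimes{\det}^{-1},\qquad L'\cong L\bigl((p-1)\rho+2\varepsilon_{N+1}\bigr)\otimes{\det}^{-1}. \]
\end{lemma}

\begin{proof}
Let $m$ be $N$ or $N+1$. Replace the elements $y_i^{p^a}$ in $\omega$ by the entries of a generic $m\times m$ matrix. We obtain a product of leading principal minors. It is a highest weight vector of the induced module $H^0(\lambda)$ of $GL_m$, where $\lambda_i=(p-1)(N-i)+p-3$ for $i\leq N$, and $\lambda_{N+1}=0$ if $m=N+1$.

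This weight is restricted. By \ref{GL}(i) the vector generates the absolutely simple $G_m$-module $L(\lambda)$. Substituting $y_i^{p^a}$ back is $G_m$-equivariant, and $\omega\neq0$ by \ref{free}. So $\omega$ generates a copy of $L(\lambda)$. Multiplication by $x_1\cdots x_m$ twists it by $\det$. The formulas follow, since ${\det}^{p-1}$ is trivial on $G_m$.
\end{proof}

\begin{lemma}\label{orbits}
Let $\bar S=\F_p[y_1,\dots,y_m]/(y_1^M,\dots,y_m^M)$ and let $V$ be a finite $\F_p[G_m]$-module. Then
\[ [V\otimes\bar S:\St_m]=\sum_{c=0}^m r_{m-c}\,p^{\binom{m-c}2}\,[V|_{G_c}:\St_c]. \]
Here $r_d$ is the number of $d$-dimensional subspaces of $\F_p^N$, and $G_c\subset G_m$ acts on $c$ of the coordinates.
\end{lemma}

\begin{proof}
The ring of $\F_M$-valued functions on the set $\Hom_{\F_p}(W,\F_M)$ is the quotient of $\F_M[y_1,\dots,y_m]$ by the elements $y_i^M-y_i$. For the filtration by degree its associated graded is $\F_M\otimes\bar S$. So $\bar S$ has the same composition factors as the permutation module on $\Hom(W,\F_p^N)$.

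The orbits in this set are classified by the image of a homomorphism. If the kernel has dimension $c$, the stabilizer is $U\rtimes G_c$, where $U$ is the unipotent radical of the parabolic subgroup preserving the kernel. Since $\St_m$ is projective and absolutely simple, the orbit contributes $\dim\Hom_{U\rtimes G_c}(\St_m,V)$. By \ref{GL}(ii) the restriction of $\St_m$ to $U\rtimes G_c$ is the sum of $p^{\binom{m-c}2}$ copies of the module induced from $\St_c$. Now apply Frobenius reciprocity.
\end{proof}

\begin{lemma}\label{multiplicities}
Both $[H_N:L]$ and $[H_{N+1}:L']$ are at most $2^Np^{\binom N2}=\dim A(n)$.
\end{lemma}

\begin{proof}
Put $V=\Lambda(W)\otimes\det$. We will apply \ref{orbits} to $V$, $V\otimes\Sym^2W^*$ and $V\otimes\Lambda^2W^*$. All weights of these algebraic representations have their entries between $-1$ and $2$. For $c\geq2$ the highest weight $\lambda$ of a $GL_c$-composition factor thus satisfies $\lambda_1-\lambda_c\leq3<p-1$. By \ref{GL}(i) such a factor stays simple over $G_c$ and is different from $\St_c$. So only $c=0$ and $c=1$ can contribute. Note that $\St_1$ is the trivial character of $G_1=\F_p^\times$.

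Let $m=N$. Then $[H_N:L]=[V\otimes\bar S:\St_N]$. The group $G_1$ acts on $V$ with weights $1$ and $2$, so $c=1$ contributes nothing. The term with $c=0$ is $2^Np^{\binom N2}$.

Now let $m=N+1$ and $\lambda'=(p-1)\rho+2\varepsilon_m$. By \ref{GL}(iii) the character of $\St_m\otimes\Sym^2W$ is
\[ \sum_i\chi\bigl((p-1)\rho+2\varepsilon_i\bigr)+\sum_{i<j}\chi\bigl((p-1)\rho+\varepsilon_i+\varepsilon_j\bigr), \]
and the second sum is the character of $\St_m\otimes\Lambda^2W$. The two sums belong to different linkage classes. So $\St_m\otimes\Sym^2W$ has a direct summand $\Pi$ whose character is the first sum.

The module $L(\lambda')\otimes\Sym^2W^*$ has highest weight $(p-1)\rho$, so it receives a nonzero map from the Weyl module $\St_m$. Hence $\St_m\otimes\Sym^2W$ maps onto $L(\lambda')$. By linkage $\Pi$ does so as well. Over $G_m$ the modules $\Pi\oplus(\St_m\otimes\Lambda^2W)$ and $\St_m\otimes\Sym^2W$ are projective with the same Brauer character, so they are isomorphic. Therefore
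\begin{align*}
[H_m:L']&\leq\dim\Hom_{G_m}(\Pi\otimes{\det}^{-1},H_m)\\
&=[V\otimes\Sym^2W^*\otimes\bar S:\St_m]-[V\otimes\Lambda^2W^*\otimes\bar S:\St_m].
\end{align*}

Since $r_{N+1}=0$ and $r_N=1$, only $c=1$ contributes, with the factor $p^{\binom N2}$. The group $G_1$ acts on $V$ with weights $1$ and $2$, each of multiplicity $2^N$. The difference of the characters of $\Sym^2W^*$ and $\Lambda^2W^*$ has the weight $-2$ once and the weight $0$ with multiplicity $N$. Among the resulting weights $-1,0,1,2$ only $0$ is divisible by $p-1$, and it has multiplicity $2^N$.
\end{proof}

\begin{corollary}\label{summands}
Let $\partial\colon H_{N+1}\to H_N$ be the map that takes the coefficient of the basis element $x_{N+1}$ of the last factor $H^*(Y)$. There are idempotents $e\in\F_p[G_N]$ and $e'\in\F_p[G_{N+1}]$ such that $eH_N$ is free of rank one over $A(n)$ and
\[ e\partial\colon e'H_{N+1}\to eH_N \]
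is an isomorphism.
\end{corollary}

\begin{proof}
Choose projections of rank one of $L$ and $L'$ onto the lines through $z$ and $z'$. By \ref{simple} they lift to primitive idempotents $e$ and $e'$. The dimensions of $eH_N$ and $e'H_{N+1}$ are the multiplicities in \ref{multiplicities}. The $\A$-module $eH_N$ contains $z$, so it equals $A(n)z$ by \ref{free}.

The map $\partial$ is induced by the bottom cell $S^1\to Y$, so it commutes with $\A$ up to sign. Since $e\partial z'=\pm z$, the map $e\partial$ is onto. By \ref{multiplicities} it is bijective.
\end{proof}

\subsection{Splitting off the Moore spectrum}\label{sub:main}

\begin{theorem}\label{main}
Let $p\geq5$ and $n\geq0$, and let $Y=S^{2p^{n+1}-1}/C_p$. The spectrum $\Sigma^\infty Y^{n+1}_+$ has a finite wedge summand $X$ such that $H^*(X;\F_p)$ is free of rank one over $A(n)$. The identity of $X$ has order $p$.
\end{theorem}

\begin{proof}
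Put $T=\Sigma^\infty Y^N_+$ and $T'=T\wedge Y_+$. Let $e$ and $e'$ be as in \ref{summands}. By \ref{action} there are self maps of $\Sph/p\wedge T$ and $\Sph/p\wedge T'$ that induce $1\otimes e$ and $1\otimes e'$. These spectra have finite endomorphism rings, so suitable powers of the self maps are idempotent. They split off summands $Z$ and $Z'$ with cohomology $H^*(\Sph/p)\otimes eH_N$ and $H^*(\Sph/p)\otimes e'H_{N+1}$.

The bottom cell gives a stable map $S^1\to\Sigma^\infty Y\to\Sigma^\infty Y_+$ of order $p$. Smashing with $T$ we get a map $\iota\colon\Sigma T\to T'$ with $p\iota=0$ and $\iota^*=\pm\partial$. By \ref{summands} the composite
\[ \Sigma Z\to\Sph/p\wedge\Sigma T\xrightarrow{1\wedge\iota}\Sph/p\wedge T'\to Z' \]
is an equivalence. Its inverse yields a map
\[ \psi\colon\Sph/p\wedge T'\to Z'\to\Sigma Z\to\Sph/p\wedge\Sigma T. \]
In cohomology $\psi$ induces $1\otimes s$, where $s\colon H_N\to H_{N+1}$ is $e$ followed by the inverse of $e\iota^*\colon e'H_{N+1}\to eH_N$. Thus $se=s$ and $e\iota^*s=e$. It follows that $\iota^*s$ is an idempotent with the same kernel as $e$. Its image is therefore isomorphic to $eH_N$.

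It remains to realize $\iota^*s$ without the Moore spectrum. Let $q\colon\Sigma^{-1}\Sph/p\to\Sph$ be the fiber of $p$. Since $p\iota=0$, there is a map $\iota'$ with $\iota=(q\wedge1)\iota'$. Consider
\[ \theta\colon\Sigma T\xrightarrow{\ \iota'\ }\Sigma^{-1}\Sph/p\wedge T'\xrightarrow{\Sigma^{-1}\psi}\Sigma^{-1}\Sph/p\wedge\Sigma T\xrightarrow{q\wedge1}\Sigma T. \]
Because $\psi^*=1\otimes s$, we have
\[ \theta^*=\iota'^*\psi^*(q\wedge1)^*=\iota'^*(q\wedge1)^*s=\iota^*s. \]
Moreover $p\theta=0$, since $pq=0$. So the positive powers of $\theta$ lie in a finite group, and one of them is idempotent. It still induces $\iota^*s$ and is killed by $p$. Its image is the required summand $\Sigma X$.
\end{proof}

\section{Examples and applications}

\begin{example}
For $n=0$ we have $z=x_1y_1^{p-3}$, and $X$ is the Moore spectrum with cells in dimensions $2p-5$ and $2p-4$ in the usual splitting of the lens space. In general $X$ has $2^{n+1}p^{n(n+1)/2}$ cells. This is the least possible number for a complex with nonzero $A(n)$-free cohomology.
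\end{example}

The class of Theorem \ref{primitive} also gives a form of James periodicity.

\begin{corollary}
For $p\geq5$ and $N\geq1$, the sum of $p^N$ copies of the Hopf line bundle over $\CP^{p^N}$ has a Thom class in $\Sph/p$-cohomology.
\end{corollary}

\begin{proof}
The Thom space is $\CP^{2M}/\CP^{M-1}$. By \ref{primitive}(i) the map $f$ factors through it and is the unit on the bottom cell.
\end{proof}

\begin{remark}\label{small}
We have realized one $\A$-module structure on $A(n)$ and make no claim about the others. The assumption $p\geq5$ is needed in the inequality \eqref{inequality} and again in the count \ref{multiplicities}. Our argument does not decide the realization problem at the primes $2$ and $3$.
\end{remark}

\appendix

\section{The homology of free $E_2$-algebras}\label{app:cohen}

The following facts are due to Cohen \cite[\S\S1--3]{Co}; for their formulation in spectra see \cite[\S5]{La}. In this appendix degrees are homological, and $p\geq5$.

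The mod $p$ homology of an $E_2$-algebra is a graded commutative algebra. It carries a natural Lie bracket of degree $1$, which is a derivation in each variable. It also carries a natural operation $\xi\colon H_d\to H_{pd+p-1}$ for odd $d$. In a tensor product of $E_2$-algebras one has $[a\otimes1,1\otimes b]=0$.

\begin{theorem}
The homology of the free $E_2$-algebra on a wedge of spheres is a free graded commutative algebra. As generators one can take a homogeneous basis of the free graded Lie algebra, with bracket of degree $1$, on the fundamental classes, together with the elements $\xi^ru$ and $\beta\xi^ru$, $r\geq1$, for each basis element $u$ of odd degree. The degree of homogeneity in each sphere is additive for products and brackets, and it is multiplied by $p$ under $\xi$.
\end{theorem}

\section{Representations of general linear groups}\label{app:GL}

Let $\varepsilon_1,\dots,\varepsilon_m$ be the weights of $W$, and let $\rho=(m-1,\dots,1,0)$. For a dominant weight $\lambda$ of the algebraic group $GL_m$ over $\F_p$, let $H^0(\lambda)$ be the induced module, $\chi(\lambda)$ its character, and $L(\lambda)$ the simple module. The weight is \textbf{restricted} if $\lambda_i-\lambda_{i+1}<p$ for all $i$. The \textbf{Steinberg module} is $\St_m=L((p-1)\rho)$. We refer to \cite[II.2, II.3, II.5, II.6]{Ja} for the statements about the algebraic group, and to \cite{Hu} and \cite[6.3.3]{Ca} for those about $G_m$.

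\begin{theorem}\label{GL}
\leavevmode
\begin{enumerate}
\item[(i)] A highest weight vector of $H^0(\lambda)$ generates $L(\lambda)$. If $\lambda$ is restricted, then $L(\lambda)$ is absolutely simple over $G_m$, and among restricted weights this $G_m$-module determines the differences $\lambda_i-\lambda_{i+1}$.
\item[(ii)] The module $\St_m$ is a Weyl module of dimension $p^{\binom m2}$, and it is projective over $\F_p[G_m]$. Its restriction to a parabolic subgroup of $G_m$ with Levi factor $G_c\times G_{m-c}$ is induced from the module $\St_c\otimes\St_{m-c}$ of the Levi factor.
\item[(iii)] \textup{(Brauer's formula and linkage.)} For a finite-dimensional $GL_m$-module $V$ one has $\chi(\lambda)\operatorname{ch}V=\sum_\nu\chi(\lambda+\nu)$, where $\nu$ runs through the weights of $V$ with multiplicities. Call the image of $\lambda+\rho$ in $(\Z/p)^m/\Sigma_m$ the linkage class of $\lambda$. All composition factors of $H^0(\lambda)$ have highest weights in the class of $\lambda$, and every $V$ splits as a direct sum according to the classes of its composition factors.
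\end{enumerate}
\end{theorem}

\end{document}
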